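\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\title[The Boltzmann equation near vacuum on the torus]
{Global existence near vacuum for the Boltzmann equation on the torus, with or without expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbs}{\mathbb S}
\newcommand{\bbt}{\mathbb T}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cT}{\mathcal T}

\begin{document}

\begin{abstract}
We consider the Boltzmann equation for hard spheres on the three-dimensional torus, which may be static or may expand with a prescribed scale factor. We prove that the vacuum is stable: every nonnegative initial datum which is small in a weighted $C^n$ norm has a unique global classical solution, and this solution stays small in a weighted supremum norm. More generally, a bounded datum with polynomial decay in velocity has a unique global bounded solution once the Knudsen number exceeds a fixed power of the ratio of its amplitude to its mass. The data need not be close to a Maxwellian or to a spatially homogeneous state. In the static case, and for slow expansion, the solutions converge uniformly to a Maxwellian. The proof applies a time-integrability argument of Illner--Shinbrot type to the spatially inhomogeneous part of the collision operator, and controls the homogeneous part by the entropy.
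\end{abstract}

\maketitle

\section{Introduction}

A gas of very low density ought to be the easiest case of the Boltzmann equation. In the whole space this is so. Illner and Shinbrot \cite{IS} proved that small localized data have global solutions, because the particles disperse and the collision rate is integrable in time. Their theorem has been extended in many directions, see for instance \cite{As,BGGL,BT,HLPZ}. In a periodic box the particles never separate. However small the mass may be, a typical particle collides infinitely often, and the solution does not stay close to free transport. The argument of \cite{IS} then gives only a lifespan proportional to the reciprocal of the size of the data. As far as we know, it has remained open whether small data on the torus have global bounded solutions. This is the question studied in the present paper.

On the torus, global renormalized solutions exist for general data \cite{DL}, but that theory gives neither boundedness nor uniqueness. Global strong solutions are known near a Maxwellian \cite{CSZ,GMM,U}, for weakly inhomogeneous data \cite{AEP,GMM}, and for data of large amplitude with small relative entropy \cite{DHWY}. A criterion for large data dynamics is studied in \cite{HJKLP}. The interplay of phase mixing with weak collisions has been analysed near Maxwellians in \cite{BCD,CLN}. The existence results just listed ask that the shape of the datum be close to a Maxwellian or to a homogeneous state, and multiplying the datum by a small constant does not achieve this.

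The situation changes if the space expands. Lee \cite{L} observed, for the homogeneous relativistic equation in a Robertson-Walker spacetime, that in covariant momentum variables the expansion puts a decaying factor in front of the collision operator. If that factor is integrable in time, it replaces dispersion, and the argument of Illner and Shinbrot closes with a time-independent weight. Strain, Taylor and Velozo Ruiz \cite{STV} recently proved the stability of the vacuum for massless particles on a torus with scale factor $t^q$, $1/3<q\leq1$. This is again a range in which the factor is integrable.

We work in a setting where the factor need not be integrable. We subtract the spatial mean from the solution, and show that the collision terms which involve the remainder have a small time integral along the rays through any given point. The spatial mean is controlled by the conservation laws and the entropy. The result is as follows. Let $m$ be the mass of the datum and let $K$ measure the ratio of its weighted supremum to $m$. If $mK^N$ is small, where $N$ is a fixed exponent, then the hard sphere Boltzmann equation has a unique global bounded solution (Theorem \ref{Thm 1}). Since the threshold is polynomial in $K$, interpolation gives the stability of the vacuum in a fixed smooth norm (Theorem \ref{Thm 2}). The constants do not depend on the scale factor, and the main case is the static torus, on which the solutions converge uniformly to a Maxwellian (Theorem \ref{Thm 3}).

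Several ingredients are adaptations of known ideas. The weighted estimate of the gain term goes back to Carleman and Arkeryd \cite{Ar,Ca}, and its compactness to Lions \cite{Li}. We use a velocity averaging lemma in the spirit of \cite{GLPS}, and the change of variables from velocity to position of \cite{BD,Guo}. The strategy of bounding velocity integrals at every point first, and the supremum afterwards, appears near Maxwellians in \cite{DHWY}. We prove all the versions that we need.

The rest of this section recalls the equation and two representations of the gain term. Section \ref{Sec prelim} contains a change of variables, the assumptions and three basic lemmas. The theorems are proved in Section \ref{Sec global}.

\subsection{The Boltzmann equation}
Let $\bbt^3=\bbr^3/\bbz^3$. We study
\begin{equation}\label{boltzmann}
\partial_tf+R^{-2}(t)\,v\cdot\nabla_xf=R^{-4}(t)\,Q(f,f),\qquad f(0)=f_0,
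\end{equation}
where $f=f(t,x,v)\geq0$, $x\in\bbt^3$ and $v\in\bbr^3$. For $R\equiv1$ this is the usual Boltzmann equation in a periodic box. For general $R$ it describes hard spheres in a Newtonian cosmological background, compare \cite{L2}: a particle has position $Rx$ and velocity $\dot Rx+v/R$. The collision operator is
\[
Q(f,g)=Q^+(f,g)-f\nu_g,\qquad \nu_g(v)=\int_{\bbr^3}|v-u|g(u)\,du,
\]
\[
Q^+(f,g)(v)=\frac1{4\pi}\int_{\bbr^3}\int_{\bbs^2}|v-u|f(v')g(u')\,d\omega\,du,
\]
with $v'=\frac{v+u}2+\frac{|v-u|}2\omega$ and $u'=\frac{v+u}2-\frac{|v-u|}2\omega$. The gain term $Q^+$ is symmetric in $f$ and $g$.

We use the following classical facts \cite{CIP,V}. The integral of $Q(f,f)$ against $1$, $v$ and $|v|^2$ vanishes. If we set
\[
D(f)=\frac1{4\pi}\iiint|v-u|\Big(\sqrt{f(v')f(u')}-\sqrt{f(v)f(u)}\Big)^2d\omega\,du\,dv,
\]
then $\int Q(f,f)\log f\,dv\leq-D(f)$ for positive $f$, whenever the gain and loss integrals converge absolutely. Finally, a probability density with finite energy and $D(f)=0$ is a Maxwellian.

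\subsection{Representations of the gain term}
The first representation is Carleman's \cite{Ca}:
\begin{equation}\label{carleman}
Q^+(f,g)(v)=\frac1\pi\int_{\bbr^3}\frac{f(z)}{|z-v|}\int_{E_{v,z}}g(y)\,dE(y)\,dz,
\end{equation}
where $E_{v,z}$ is the plane $\{y:(y-v)\cdot(z-v)=0\}$. In other words, we integrate $f(z)g(y)$ against the measure $\pi^{-1}\delta((y-v)\cdot(z-v))\,dy\,dz$. This measure is symmetric in $y$ and $z$, and on its support
\begin{equation}\label{energy}
|y|^2+|z|^2=|v|^2+|y+z-v|^2\geq|v|^2.
\end{equation}

The second representation is obtained by writing the delta function as a Fourier integral. Put $\hat g(\xi)=\int e^{i\xi\cdot u}g(u)\,du$ and
\[
I(\lambda,v)=\iint f(v+b)g(v+b')e^{i\lambda b\cdot b'}db'\,db
=\int f(v+b)e^{-i\lambda b\cdot v}\hat g(\lambda b)\,db.
\]
By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{I bound}
|I(\lambda,v)|\leq\int|f(v+b)||\hat g(\lambda b)|\,db
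\leq\min\Big\{\|f\|_{L^1}\|g\|_{L^1},\ \Big|\frac{2\pi}\lambda\Big|^{3/2}\|f\|_{L^2}\|g\|_{L^2}\Big\},
\end{equation}
so $I$ is integrable in $\lambda$. If $f$ and $g$ are continuous with compact support, the coarea formula shows that $I(\cdot,v)$ is the Fourier transform of the continuous function
\[
\sigma\mapsto\int\frac{f(v+b)}{|b|}\int_{b\cdot b'=\sigma}g(v+b')\,dE(b')\,db.
\]
Fourier inversion at $\sigma=0$ and \eqref{carleman} give
\begin{equation}\label{fourier}
Q^+(f,g)(v)=\frac1{2\pi^2}\int_\bbr I(\lambda,v)\,d\lambda.
\end{equation}
By approximation, \eqref{fourier} holds for almost every $v$ whenever $f$ and $g$ belong to $L^2\cap L^1((1+|v|)dv)$. Indeed, the left side converges in $L^1$ and the right side converges uniformly.

\section{Preliminaries}\label{Sec prelim}

We first rescale the equation so that the mass is one and time is counted in collisions. We then state the assumptions and prove three lemmas, none of which uses the nonlinear equation.

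\subsection{Change of variables}
Let $m=\iint f_0\,dx\,dv>0$, and define
\[
F=\frac fm,\qquad s=m\int_0^tR^{-4}(t')\,dt',\qquad s_\infty=m\int_0^\infty R^{-4}(t')\,dt'\in(0,\infty].
\]
Then \eqref{boltzmann} becomes
\begin{equation}\label{rescaled}
\cT F=Q(F,F),\qquad \cT=\partial_s+a(s)\,v\cdot\nabla_x,\qquad a=\frac{R^2}m,
\end{equation}
for $0\leq s<s_\infty$, and $F_0=f_0/m$ has mass one. We write
\[
A(s)=\int_0^sa(\tau)\,d\tau=\int_0^tR^{-2}(t')\,dt'.
\]
The characteristics of $\cT$ are the curves $s\mapsto(x+A(s)v,v)$. All transport equations are understood in the mild sense, that is, in integrated form along almost every characteristic. A bar denotes the mean over $\bbt^3$, so that $\bar F(s,v)=\int F(s,x,v)\,dx$.

\subsection{Main assumptions}\mbox{}\medskip

\noindent{\bf Scale factor.} The function $R$ is continuous on $[0,\infty)$, and $R\geq1$. Consequently
\begin{equation}\label{fast}
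a(s)\geq\frac1m,\qquad A(s)-A(\tau)\geq\frac{s-\tau}m\quad\text{for}\quad\tau\leq s.
\end{equation}

\noindent{\bf Weight function.} We fix a number $k>8$. We write $\jp v=(1+|v|^2)^{1/2}$ and
\[
\|g\|_\ell=\operatorname{ess\,sup}\,\jp v^\ell|g|,
\]
where the supremum is over $(x,v)$, or over $v$ if $g$ depends only on $v$. Lebesgue norms are written $\|\cdot\|_{L^p}$. By a \emph{solution} we mean a nonnegative mild solution for which $\|F(s)\|_k$ is bounded on compact time intervals.\medskip

\noindent{\bf Initial data.} The datum $f_0$ is measurable and nonnegative, and $0<\|f_0\|_k<\infty$. We set
\begin{equation}\label{K}
K=1+\frac{\|f_0\|_k}m,
\end{equation}
so that $\|F_0\|_k\leq K$. The number $K$ does not change when $f_0$ is multiplied by a constant.\medskip

Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $k$. Pointwise inequalities hold almost everywhere. We often use $|v-u|\leq\jp v\jp u$, and the following consequence of Duhamel's formula. If $\cT h+\nu h=q$ with $\nu\geq0$, and $\jp v^\ell|q|\leq X\nu+Y$ for constants $X,Y\geq0$, then
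\begin{equation}\label{comparison}
\jp v^\ell|h(s)|\leq\max\{\|h(0)\|_\ell,X\}+Ys.
\end{equation}
This holds for each $v$ separately, and from any initial time.

\subsection{Basic lemmas}
The first lemma shows that $Q^+(f,g)$ is small pointwise when $g$ is small only weakly.

\begin{lemma}\label{Lem gain}
Let $\|f\|_k$ and $\|g\|_k$ be finite. For every $\Lambda>0$,
\begin{equation}\label{gain 1}
|Q^+(f,g)(v)|\leq C\int_{-\Lambda}^\Lambda\int_{\bbr^3}|f(v+b)||\hat g(\lambda b)|\,db\,d\lambda
+C\Lambda^{-1/2}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
Moreover,
\begin{equation}\label{gain 2}
\|Q^+(f,g)\|_0\leq C\big(\|f\|_{L^1}\|g\|_{L^1}\big)^{1/3}\big(\|f\|_{L^2}\|g\|_{L^2}\big)^{2/3}.
\end{equation}
In particular $\|Q^+(f,f)\|_0\leq C\|f\|_0^{2/3}\|f\|_{L^1}^{4/3}$.
\end{lemma}
\begin{proof}
Split the integral \eqref{fourier} at $|\lambda|=\Lambda$ and use \eqref{I bound}. This gives \eqref{gain 1}. The first term in \eqref{gain 1} is at most $C\Lambda\|f\|_{L^1}\|g\|_{L^1}$, and optimizing in $\Lambda$ gives \eqref{gain 2}. The last claim follows from $\|f\|_{L^2}^2\leq\|f\|_0\|f\|_{L^1}$.
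\end{proof}

The second lemma supplies integrability in time for functions with zero spatial mean.

\begin{lemma}\label{Lem averaging}
Let $\cT h=q$ on an interval $J=[\sigma,\sigma']$, with $\bar h=\bar q=0$. For every complex function $\varphi(v)$ with $|\varphi|\leq\jp v$,
\[
\Big\|\int h\varphi\,dv\Big\|_{L^2(J\times\bbt^3)}
\leq Cm^{1/2}\Big(\|\jp v^3h(\sigma)\|_{L^2_{x,v}}+\int_J\|\jp v^3q(\tau)\|_{L^2_{x,v}}d\tau\Big).
\]
The constant does not depend on $J$ or $\varphi$.
\end{lemma}
\begin{proof}
Let $g(x,v)$ have zero spatial mean and Fourier coefficients $g_j(v)$, $j\in\bbz^3\setminus\{0\}$. The $j$-th coefficient of $\int g(x-\varrho v,v)\varphi(v)\,dv$ is $\int g_j\varphi\,e^{-2\pi i\varrho j\cdot v}dv$. We apply Plancherel's theorem in $\varrho$, and then the Cauchy--Schwarz inequality on planes. Since $\int_E\jp v^{-4}dE\leq\pi$ for every plane $E$, we obtain
\[
\int_\bbr\Big|\int g_j\varphi\,e^{-2\pi i\varrho j\cdot v}dv\Big|^2d\varrho
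=\frac1{|j|}\int_\bbr\Big|\int_{v\cdot j=r|j|}g_j\varphi\,dE\Big|^2dr
\leq\pi\int\jp v^6|g_j|^2dv.
\]
We sum over $j$ and substitute $\varrho=A(s)-A(\tau)$, for which $ds\leq m\,d\varrho$ by \eqref{fast}. This gives
\[
\int_\tau^{\sigma'}\Big\|\int g\big(x-(A(s)-A(\tau))v,v\big)\varphi(v)\,dv\Big\|_{L^2_x}^2ds
\leq\pi m\|\jp v^3g\|_{L^2_{x,v}}^2.
\]
The lemma follows from Duhamel's formula and Minkowski's inequality.
\end{proof}

The third lemma turns a bound which holds on average in space into a bound at each point. The rays through a point form an expanding family with scale factor $\varrho=A(s)-A(\tau)$, and the Jacobian $\varrho^{-3}$ is the counterpart of the factor $R^{-3}$ in \cite{L}.

\begin{lemma}\label{Lem rays}
Let $0<\nu_0\leq1$, $0<\zeta\leq m$, $V\geq1$, $B,\beta\geq0$ and $\Phi(\tau,y)\geq0$. Suppose that $S=S(\tau,y,v)$ satisfies
\[
|S|\leq B\jp v^{1-k}\quad\text{for all }v,\qquad|S|\leq\beta+\Phi(\tau,y)\quad\text{for }|v|\leq V.
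\]
Then, for almost every $x$ and with $\varrho=A(s)-A(\tau)$,
\begin{multline*}
\int_0^se^{-\nu_0(s-\tau)}\int\jp v^2|S(\tau,x-\varrho v,v)|\,dv\,d\tau\\
\leq CB\zeta+\frac C{\nu_0}\Big(\frac BV+\beta V^5\Big)
+CV^5\Big(\frac m\zeta\Big)^3\int_0^se^{-\nu_0(s-\tau)}\|\Phi(\tau)\|_{L^1(\bbt^3)}d\tau.
\end{multline*}
The same bound holds with $\bar S(\tau,v)$ in place of $S(\tau,x-\varrho v,v)$.
\end{lemma}
\begin{proof}
The map $(\tau,x,v)\mapsto(\tau,x-\varrho v,v)$ preserves measure. Hence, for almost every $x$, the hypotheses hold at $y=x-\varrho v$ for almost every $(\tau,v)$. By the first hypothesis, the region $s-\tau\leq\zeta$ contributes at most $CB\zeta$, and the region $|v|>V$ at most $CBV^{6-k}/\nu_0\leq CB/(V\nu_0)$.

In the remaining region $\varrho\geq\zeta/m$, by \eqref{fast}. A ball of radius $\varrho V$ is covered by $C(1+\varrho V)^3$ unit cubes, so
\[
\int_{|v|\leq V}\Phi(\tau,x-\varrho v)\,dv
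=\varrho^{-3}\int_{|y-x|\leq\varrho V}\Phi(\tau,y)\,dy
\leq C(\varrho^{-3}+V^3)\|\Phi(\tau)\|_{L^1(\bbt^3)}.
\]
The second hypothesis now gives the other two terms. The claim for $\bar S$ follows by integrating the estimate over $x$.
\end{proof}

\section{Global existence}\label{Sec global}

We begin with the weighted estimates and the local theory. Section \ref{Sec pointwise} contains the a priori estimates, which give global existence in Section \ref{Sec theorem}. The limit $t\to\infty$ is treated in Section \ref{Sec asymptotic}.

\subsection{Weight function}
The reason for choosing a polynomial weight is that, for large $v$, the weighted gain term is bounded by a fraction $\theta<1$ of the loss term, up to a term of lower order. For $p=p(v)\geq0$ define
\[
G_\ell[p](v)=\frac1\pi\int\frac{p(z)}{|z-v|}\int_{E_{v,z}\cap\{|y|\geq|z|\}}\jp y^{-\ell}dE(y)\,dz.
\]
We split \eqref{carleman} according to which of $|y|$ and $|z|$ is larger. By the symmetry of the measure,
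\begin{equation}\label{split}
|Q^+(f,g)|\leq\|g\|_\ell\,G_\ell[|f|]+\|f\|_{\ell'}\,G_{\ell'}[|g|].
\end{equation}

\begin{lemma}\label{Lem weight}
There is $\theta\in(0,1)$ such that for $\ell,\ell'\in\{k-2,k-1,k\}$ and $p\geq0$,
\begin{gather}
G_\ell[p]\leq C\|p\|_{\ell'}\jp v^{1-\ell},\label{weight 1}\\
2\jp v^\ell G_\ell[p]\leq\theta\nu_p+C\min\Big\{\|p\|_\ell,\ \jp v^{2/3}\|p\|_0^{1/3}\Big(\int\jp z^2p\,dz\Big)^{2/3}\Big\}.\label{weight 2}
\end{gather}
In particular,
\begin{equation}\label{crude}
|Q^+(f,g)|+|f\nu_g|\leq C\|f\|_\ell\|g\|_\ell\jp v^{1-\ell}.
\end{equation}
\end{lemma}
\begin{proof}
For any plane $E$ and any $r\geq0$, polar coordinates give
\[
\int_{E\cap\{|y|\geq r\}}\jp y^{-\ell}dE\leq\frac{2\pi}{\ell-2}(1+r^2)^{1-\ell/2}.
\]
By \eqref{energy} we may take $r^2=\max\{|z|^2,|v|^2-|z|^2\}$ in the definition of $G_\ell$. Thus
\begin{equation}\label{G}
2G_\ell[p]\leq\frac4{\ell-2}\int\frac{p(z)}{|z-v|}\max\Big\{\frac{\jp v^2}2,\jp v^2-|z|^2\Big\}^{1-\ell/2}dz.
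\end{equation}
Since $\int\jp z^{-\ell'}|z-v|^{-1}dz\leq C\jp v^{-1}$, this proves \eqref{weight 1}. Then \eqref{crude} follows from \eqref{split}.

Since $\ell>6$, we can choose $\eta\in(0,1)$ and $\theta\in(0,1)$ such that, for the three values of $\ell$,
\[
\frac4{\ell-2}(1-\eta)^{-2}(1-\eta^2)^{1-\ell/2}\leq\theta.
\]
If $\jp z\leq\eta\jp v$, then $|z-v|\geq(1-\eta)\jp v$ and $\jp v^2-|z|^2\geq(1-\eta^2)\jp v^2$. So this region contributes at most $\theta\jp v^{-\ell}\nu_p$ to \eqref{G}. The rest contributes at most $C\jp v^{-\ell}$ times
\[
\jp v^2\int_{\jp z>\eta\jp v}\frac{p(z)}{|z-v|}\,dz.
\]
This quantity is at most $C\|p\|_\ell$, because $\jp v^2\leq C\jp z^2$ in the integral. For the other bound in \eqref{weight 2} we apply the inequality
\[
\int\frac{g(z)}{|z-v|}\,dz\leq C\|g\|_0^{1/3}\|g\|_{L^1}^{2/3}
\]
to the restriction $g$ of $p$ to $\{\jp z>\eta\jp v\}$, for which $\|g\|_{L^1}\leq C\jp v^{-2}\int\jp z^2p\,dz$.
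\end{proof}

The local theory uses the iteration of Kaniel--Shinbrot type \cite{KS} in which the loss term is kept on the left side.

\begin{lemma}\label{Lem local}
There is $c_0\in(0,1]$ such that, if $F_0\geq0$ and $\|F_0\|_k\leq P$, then \eqref{rescaled} has a solution on $[0,c_0/P]\cap[0,s_\infty)$ with $\|F(s)\|_k\leq2P$. The same is true from any initial time. Solutions are unique. If $F_0\in C^2$ and $\|\partial^\alpha_{x,v}F_0\|_k<\infty$ for $|\alpha|\leq2$, then the solution is of class $C^1$ in $(s,x,v)$ as long as it exists.
\end{lemma}
\begin{proof}
Let $F^0=0$, and define $F^{i+1}\geq0$ on $[0,T]$ by
\[
\cT F^{i+1}+\nu_{F^i}F^{i+1}=Q^+(F^i,F^i),\qquad F^{i+1}(0)=F_0.
\]
If $\|F^i\|_k\leq2P$, then $\jp v^kQ^+(F^i,F^i)\leq2P(\theta\nu_{F^i}+CP)$ by \eqref{split} and \eqref{weight 2}. By \eqref{comparison},
\[
\|F^{i+1}\|_k\leq\max\{P,2\theta P\}+CP^2T\leq2P
\]
for $T\leq c_0/P$, if $c_0$ is small.

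Next let $\ell\in\{k-2,k-1\}$, $p\geq0$ and $\|p\|_k,\|\tilde p\|_k\leq2P$. We use \eqref{split} with $\ell'=k$, together with \eqref{weight 1} and \eqref{weight 2}, to get
\begin{equation}\label{linear}
\jp v^\ell\big|2Q^+(p,h)-\tilde p\,\nu_h\big|\leq(\theta\nu_p+CP)\|h\|_\ell.
\end{equation}
The differences $h^i=F^i-F^{i-1}$ satisfy, for $i\geq1$,
\[
\cT h^{i+1}+\nu_ph^{i+1}=2Q^+(p,h^i)-\tilde p\,\nu_{h^i},\qquad h^{i+1}(0)=0,
\]
with $p=(F^i+F^{i-1})/2$ and $\tilde p=(F^{i+1}+F^i)/2$. Hence
\[
\sup_{[0,T]}\|h^{i+1}\|_{k-1}\leq(\theta+CPT)\sup_{[0,T]}\|h^i\|_{k-1}.
\]
For small $c_0$ the sequence $F^i$ converges, and by \eqref{crude} its limit is a solution.

Now suppose that $p\geq0$, that $\|p\|_k$ and $\|h\|_\ell$ are bounded on $[0,T]$, and that $\cT h=Q(p,h)+Q(h,p)+q$. We apply \eqref{linear} and \eqref{comparison} on successive short intervals and absorb the terms containing $h$. This gives
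\begin{equation}\label{stability}
\sup_{[0,T]}\|h\|_\ell\leq C'\Big(\|h(0)\|_\ell+\sup_{[0,T]}\|q\|_\ell\Big),
\end{equation}
where $C'$ depends on $T$ and on the bound for $p$. The difference of two solutions satisfies such an equation, with $p$ their mean and $q=0$. This proves uniqueness.

For the regularity, let $w=(w_1,w_2)\in\bbr^6$ with $|w|\leq1$. The translation
\[
\tau_wF(s,x,v)=F(s,x+w_1+A(s)w_2,v+w_2)
\]
commutes with $\cT$ and $Q$. Put $\Delta_w=\tau_w-\tau_{-w}$ and $\Sigma_w=(\tau_w+\tau_{-w})/2$, so that
\[
\Delta_wQ(f,g)=Q(\Sigma_wf,\Delta_wg)+Q(\Delta_wf,\Sigma_wg).
\]
Then \eqref{stability} with $p=\Sigma_wF$ and $q=0$ gives $\|\Delta_wF\|_{k-1}\leq C'|w|$. Similarly, \eqref{stability} applies to $\Delta_w\Delta_{w'}F$ with $p=\Sigma_w\Sigma_{w'}F$ and with $q$ bilinear in the first differences. By \eqref{crude} we have $\|q\|_{k-2}\leq C'|w||w'|$, so $\|\Delta_w\Delta_{w'}F\|_{k-2}\leq C'|w||w'|$. Thus $F(s)$ is bounded in $W^{2,\infty}_{x,v}$ on $[0,T]$. It is also Lipschitz in $s$ along characteristics, so by interpolation $F$ and $\nabla_{x,v}F$ are continuous in $(s,x,v)$. By dominated convergence $Q(F,F)$ is continuous, and by the equation so is $\partial_sF$.
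\end{proof}

By \eqref{crude}, solutions conserve mass, momentum and energy. They also satisfy the $H$ theorem: with $H(F)=\iint F\log F\,dx\,dv$,
\begin{equation}\label{H}
H(F(s))+\int_\sigma^s\int D(F(\tau,x))\,dx\,d\tau\leq H(F(\sigma)),\qquad\sigma\leq s.
\end{equation}
To justify this where $F$ vanishes, note that $F_\delta=F+\delta\jp v^{-k}$ solves $\cT F_\delta=Q(F_\delta,F_\delta)+O(\delta\jp v^{1-k})$. Multiplying by $1+\log F_\delta$ gives \eqref{H} for $F_\delta$, with an error $O(\delta|\log\delta|)$. We then let $\delta\to0$.

\subsection{Pointwise estimates}\label{Sec pointwise}
In this part $F$ is a solution of \eqref{rescaled} on $[0,T]$, $K$ is given by \eqref{K}, and $\bar\nu=\nu_{\bar F}$. The first lemma needs no smallness.

\begin{lemma}\label{Lem mean}
There is a constant $c_1\in(0,1]$ such that, with $\nu_0=c_1/K$,
\[
\int\bar F\,dv=1,\qquad\int\jp v^2\bar F\,dv\leq CK,\qquad\bar\nu(s,v)\geq\nu_0\jp v.
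\]
\end{lemma}
\begin{proof}
The first two claims are the conservation laws. By Jensen's inequality and \eqref{H},
\[
\int\bar F\log\bar F\,dv\leq H(F(s))\leq H(F_0)\leq\log K.
\]
Fix $(s,v)$ and let $r=\bar\nu(s,v)>0$. We compare $\bar F$ with the probability density $\psi(u)=(8\pi r^3)^{-1}e^{-|u-v|/r}$:
\[
0\leq\int\bar F\log\frac{\bar F}\psi\,du\leq\log K+\log(8\pi r^3)+1.
\]
Hence $\bar\nu\geq cK^{-1/3}$. Moreover $|v|\leq\bar\nu+\int|u|\bar F\,du\leq\bar\nu+CK^{1/2}$. Together these give $\jp v\leq CK^{5/6}\bar\nu$.
\end{proof}

The next lemma is the main step. At every point, the solution is its spatial mean, plus a damped free flow, plus a remainder which is small in $L^1_v$ uniformly in time.

\begin{lemma}\label{Lem decomposition}
Suppose that $m\leq1$ and $\|F(s)\|_k\leq M$ on $[0,T]$, where $M\geq1$. Then
\begin{equation}\label{decomposition}
F(s,x,v)=\bar F(s,v)+e^{-\int_0^s\bar\nu(\tau,v)d\tau}\Big(F_0(x-A(s)v,v)-\bar F_0(v)\Big)+r(s,x,v),
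\end{equation}
where, for every $s\in[0,T]$ and almost every $x$,
\begin{equation}\label{remainder}
\int\jp v^2|r(s,x,v)|\,dv\leq CKM^3m^{1/48}.
\end{equation}
\end{lemma}
\begin{proof}
Let $h=F-\bar F$. By the symmetry of $Q^+$, equation \eqref{rescaled} reads
\[
\cT F+\bar\nu F=Q^+(\bar F,\bar F)+S,\qquad S=Q^+(F+\bar F,h)-F\nu_h.
\]
Subtracting the spatial mean of this equation gives $\cT h+\bar\nu h=S-\bar S$. Hence \eqref{decomposition} holds with
\begin{equation}\label{r}
r(s,x,v)=\int_0^se^{-\int_\tau^s\bar\nu}\Big(S(\tau,x-\varrho v,v)-\bar S(\tau,v)\Big)d\tau,\qquad\varrho=A(s)-A(\tau).
\end{equation}
We will estimate \eqref{r} by Lemma \ref{Lem rays}. By \eqref{crude}, its first hypothesis holds with $B=CM^2$.

For the second hypothesis, let $V\geq1$ and $0<\delta\leq1$. We apply \eqref{gain 1} with $\Lambda=\delta^{-2}$. Since $(F+\bar F)(v+b)\leq CM\jp v^4\jp b^{-4}$, we obtain
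\[
|Q^+(F+\bar F,h)|\leq CM^2\delta+CM\jp v^4\Phi_1,\qquad
\Phi_1=\int_{|\lambda|\leq\delta^{-2}}\int\jp b^{-4}|\hat h(\lambda b)|\,db\,d\lambda,
\]
where the Fourier transform is in the velocity variable. The function $\nu_h$ is Lipschitz in $v$ with constant $\|h\|_{L^1_v}\leq CM$. Comparing it with its mean over a ball of radius $\delta$, we find
\[
|\nu_h(v)|\leq CM\delta+C\delta^{-3}\jp v^5\Phi_2,\qquad\Phi_2=\int\jp z^{-5}|\nu_h(z)|\,dz.
\]
The functions $\Phi_1$ and $\Phi_2$ depend on time and position, but not on $v$. Since $F\leq M\jp v^{-5}$, the second hypothesis of Lemma \ref{Lem rays} holds with
\[
\beta=CM^2\delta,\qquad\Phi=CM(V^4\Phi_1+\delta^{-3}\Phi_2).
\]

It remains to estimate $\Phi$. We have $\cT h=q$ with $q=Q(F,F)-\overline{Q(F,F)}$. By \eqref{crude}, $\|\jp v^3h\|_{L^2_{x,v}}\leq CM$ and $\|\jp v^3q\|_{L^2_{x,v}}\leq CM^2$. Let $J\subset[0,T]$ be an interval of length at most one. We apply Lemma \ref{Lem averaging} with $\varphi(u)=e^{i\xi\cdot u}$ and with $\varphi(u)=|z-u|/\jp z$. This gives, uniformly in $\xi$ and $z$,
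\[
\|\hat h(\xi)\|_{L^1(J\times\bbt^3)}+\jp z^{-1}\|\nu_h(z)\|_{L^1(J\times\bbt^3)}\leq CM^2m^{1/2}.
\]
Therefore $\|\Phi\|_{L^1(J\times\bbt^3)}\leq CM^3m^{1/2}(V^4\delta^{-2}+\delta^{-3})$. Summing over unit intervals,
\[
\int_0^se^{-\nu_0(s-\tau)}\|\Phi(\tau)\|_{L^1}d\tau\leq C\nu_0^{-1}M^3m^{1/2}(V^4\delta^{-2}+\delta^{-3}).
\]
We now use $\bar\nu\geq\nu_0=c_1/K$ in \eqref{r}, and Lemma \ref{Lem rays} with $\zeta=m$:
\[
\int\jp v^2|r|\,dv\leq CKM^3\Big(m+V^{-1}+\delta V^5+m^{1/2}V^5(V^4\delta^{-2}+\delta^{-3})\Big).
\]
The choice $\delta=V^{-6}$ and $V=m^{-1/48}$ gives \eqref{remainder}.
\end{proof}

Once the remainder is small, we recover a bound for $F$ which does not involve $M$. We set
\[
N_0=18k+10.
\]

\begin{lemma}\label{Lem apriori}
There are constants $c_2>0$ and $C_1\geq1$ with the following property. If the remainder in \eqref{decomposition} satisfies $\int\jp v^2|r|\,dv\leq c_2K^{-2}$ on $[0,T]\times\bbt^3$, then
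\[
\sup_{[0,T]}\|F(s)\|_k\leq C_1K^{N_0}.
\]
\end{lemma}
\begin{proof}
Write $M_\ell=\sup_{[0,T]}\|F(s)\|_\ell$. Both $M_0$ and $M_k$ are finite.\medskip

\noindent Step 1. (Velocity integrals.) By \eqref{decomposition} and Lemma \ref{Lem mean},
\[
\bar F-e^{-\nu_0s}\bar F_0-|r|\leq F\leq\bar F+K\jp v^{-k}+|r|.
\]
We take $c_2\leq c_1/4$. The upper bound gives
\begin{equation}\label{local energy}
\int\jp v^2F(s,x,v)\,dv\leq CK.
\end{equation}
Let $s_0=c_0/K$, with $c_0$ as in Lemma \ref{Lem local}. For $s\geq s_0$ we have $1-e^{-\nu_0s}\geq c_0c_1K^{-2}/2$. If also $c_2\leq c_0c_1/4$, the lower bound gives
\begin{equation}\label{local mass}
\int F(s,x,v)\,dv\geq cK^{-2}\qquad\text{for}\quad s\geq s_0.
\end{equation}
The lower bound also gives $\nu_F\geq\jp v(\nu_0-CKe^{-\nu_0s}-c_2K^{-2})$. So there is a time $s_1=CK^2$ such that
\begin{equation}\label{local frequency}
\nu_F(s,x,v)\geq\nu_0/2\qquad\text{for}\quad s\geq s_1.
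\end{equation}

\noindent Step 2. (The unweighted bound.) By Lemma \ref{Lem gain} and \eqref{local energy}, we have $Q^+(F,F)\leq CM_0^{2/3}K^{4/3}$. By \eqref{local frequency}, along almost every characteristic,
\[
\int_0^se^{-\int_\tau^s\nu_F}d\tau\leq s_1+\frac2{\nu_0}\leq CK^2.
\]
Duhamel's formula for $\cT F+\nu_FF=Q^+(F,F)$ now gives $M_0\leq K+CK^{10/3}M_0^{2/3}$. Hence
\begin{equation}\label{unweighted}
M_0\leq CK^{10}.
\end{equation}

\noindent Step 3. (The weighted bound.) For $s\leq s_0$ we have $\|F(s)\|_k\leq2K$ by Lemma \ref{Lem local}. Let $s\geq s_0$. By \eqref{split}, \eqref{weight 2}, \eqref{local energy} and \eqref{unweighted},
\[
\jp v^kQ^+(F,F)\leq M_k\big(\theta\nu_F+CK^4\jp v^{2/3}\big).
\]
By \eqref{local energy} and \eqref{local mass}, $\nu_F\geq cK^{-2}|v|-CK$. So there is $V_1=CK^{18}$ such that
\[
\jp v^kQ^+(F,F)\leq\frac{1+\theta}2M_k\,\nu_F\qquad\text{for}\quad|v|\geq V_1,\quad s\geq s_0.
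\]
For these velocities, \eqref{comparison} from the time $s_0$ gives $\jp v^kF\leq\max\{2K,\frac{1+\theta}2M_k\}$. For $|v|\leq V_1$, \eqref{unweighted} gives $\jp v^kF\leq CK^{10+18k}$. Altogether
\[
M_k\leq\max\Big\{CK^{N_0},\frac{1+\theta}2M_k\Big\},
\]
and the lemma follows because $\theta<1$.
\end{proof}

\subsection{Global existence}\label{Sec theorem}
We can now state and prove the existence theorems.

\begin{theorem}\label{Thm 1}
Let $k>8$, $N_0=18k+10$ and $N=144(N_0+1)$. There are positive constants $\varepsilon$ and $C_1$, depending only on $k$, such that the following holds for every continuous scale factor $R\geq1$, and in particular for $R\equiv1$. Let $f_0\geq0$ be measurable with $0<\|f_0\|_k<\infty$, and let $m$ be its mass. If
\begin{equation}\label{smallness}
mK^N\leq\varepsilon,\qquad K=1+\frac{\|f_0\|_k}m,
\end{equation}
then the Boltzmann equation \eqref{boltzmann} has a unique global nonnegative mild solution with $\|f(t)\|_k$ locally bounded. It conserves mass, momentum and energy, and
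\begin{equation}\label{bound}
\sup_{0\leq t<\infty}\|f(t)\|_k\leq C_1mK^{N_0}.
\end{equation}
\end{theorem}
\begin{proof}
Let $C_1$ be the constant of Lemma \ref{Lem apriori}, and put $M=2C_1K^{N_0}$. If $\varepsilon$ is small, then \eqref{smallness} gives $m\leq1$, and the right side of \eqref{remainder} is at most
\[
CK^{1+3N_0}m^{1/48}=CK^{-2}(mK^N)^{1/48}\leq c_2K^{-2}.
\]
By Lemmas \ref{Lem decomposition} and \ref{Lem apriori}, any solution of \eqref{rescaled} with $\|F\|_k\leq M$ on an interval $[0,T]$ then satisfies $\|F\|_k\leq M/2$ there.

We have $\|F_0\|_k\leq M/2$. Suppose that the solution exists on $[0,T]$ with the bound $M/2$. Lemma \ref{Lem local} extends it to $[0,T+2c_0/M]\cap[0,s_\infty)$ with the bound $M$, and the bound $M/2$ follows on this larger interval. The step $2c_0/M$ is fixed, so the solution exists on $[0,s_\infty)$. Returning to $f=mF$ gives \eqref{bound}.
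\end{proof}

For an integer $n$, let
\[
|\!|\!|f_0|\!|\!|_n=\max_{|\alpha|\leq n}\|\partial_{x,v}^\alpha f_0\|_n.
\]

\begin{theorem}\label{Thm 2}
Let $k>8$ and let $n\geq N(k+6)$ be an integer. There are positive constants $\varepsilon_0$ and $C$, depending only on $k$ and $n$, such that the following holds for every continuous scale factor $R\geq1$. If $f_0\in C^n(\bbt^3\times\bbr^3)$ is nonnegative and $|\!|\!|f_0|\!|\!|_n\leq\varepsilon_0$, then \eqref{boltzmann} has a unique global nonnegative classical solution with $\|f(t)\|_k$ locally bounded, and
\[
\sup_{0\leq t<\infty}\|f(t)\|_k\leq C|\!|\!|f_0|\!|\!|_n.
\]
\end{theorem}
\begin{proof}
Here the constants may depend on $n$. Put $X=|\!|\!|f_0|\!|\!|_n$. We may assume $X>0$, and we have $m\leq CX$. We convolve $f_0$ in $(x,v)$, at a scale $\delta\leq1$, with a compactly supported smooth kernel of integral one whose moments of orders $1,\dots,n-1$ vanish. Taylor's formula gives $\|f_0\|_0\leq C\delta^{-6}m+C\delta^nX$. With $\delta^{n+6}=m/(CX)$ we obtain
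\[
\|f_0\|_0\leq Cm^{\frac n{n+6}}X^{\frac6{n+6}},\qquad
\|f_0\|_k\leq\|f_0\|_0^{1-\frac kn}X^{\frac kn}\leq Cm\Big(\frac Xm\Big)^{\frac{k+6}{n+6}}.
\]
Since $N(k+6)\leq n+6$ and $X/m\geq c$, it follows that $mK^N\leq CX$. So \eqref{smallness} holds if $\varepsilon_0$ is small, and \eqref{bound} gives $\|f(t)\|_k\leq C_1mK^N\leq CX$. The solution is classical by Lemma \ref{Lem local}.
\end{proof}

\subsection{Asymptotic behaviour}\label{Sec asymptotic}
Let $\mu(v)$ be the Maxwellian with the same mass, momentum and energy as $F_0=f_0/m$.

\begin{theorem}\label{Thm 3}
Let $f$ be the solution of Theorem \ref{Thm 1}, or a nonzero solution of Theorem \ref{Thm 2}.
\begin{enumerate}
\item[(i)] If $\int_0^\infty R^{-4}dt=\infty$, and in particular if $R\equiv1$, then $\|f(t)-m\mu\|_\ell\to0$ as $t\to\infty$, for every $\ell<k$.
\item[(ii)] If $\int_0^\infty R^{-4}dt<\infty$, then $f(t,x+v\int_0^tR^{-2}dt',v)$ converges in the norm $\|\cdot\|_{k-1}$.
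\end{enumerate}
\end{theorem}
\begin{proof}
In this proof the constants may depend on the solution. By \eqref{crude}, $\|Q(F,F)\|_{k-1}$ is bounded. In case (ii) we have $s_\infty<\infty$, and the claim follows at once. In case (i) we have $s_\infty=\infty$, and we argue in three steps.\medskip

\noindent Step 1. (A sequence of times.) We have $H(F)-H(\mu)=\iint F\log(F/\mu)\geq0$, so $\int_0^\infty\int D(F)\,dx\,ds<\infty$ by \eqref{H}. The Cauchy--Schwarz inequality gives
\begin{equation}\label{Q by D}
\|Q(F,F)\|_{L^1_v}\leq CD(F)^{1/2}.
\end{equation}
Since $\jp v^6|Q(F,F)|\leq C$, we also have $\|\jp v^3Q(F,F)\|_{L^2_{x,v}}^2\leq C\|Q(F,F)\|_{L^1_{x,v}}$. Hence for each integer $i\geq1$ there is an interval $J_i\subset[i,\infty)$ of length $i$ such that
\[
\int_{J_i}\Big(\|\jp v^3Q(F,F)\|_{L^2_{x,v}}+\int D(F)\,dx\Big)ds\leq1.
\]
Let $h=F-\bar F$. By Lemma \ref{Lem averaging}, $\|\hat h(\xi)\|_{L^2(J_i\times\bbt^3)}\leq C$ uniformly in $i$ and $\xi$. So there are times $s_i\in J_i$ with
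\begin{equation}\label{good times}
\int_{\bbt^3}\Big(D(F(s_i,x))+\int e^{-|\xi|^2}|\hat h(s_i,x,\xi)|^2d\xi\Big)dx\leq\frac Ci.
\end{equation}
After passing to a subsequence, the integrand in \eqref{good times} tends to zero for almost every $x$, and $\bar F(s_i)$ converges weak-$*$ to a function $g(v)$. By the weighted bound, $g$ has the same mass, momentum and energy as $F_0$. By Lemma \ref{Lem mean}, $\nu_g\geq\nu_0$.\medskip

\noindent Step 2. (Convergence in $L^1$.) Fix such an $x$, and let $g_i=F(s_i,x,\cdot)$. Every weak-$*$ cluster point of $g_i$ has Fourier transform $\hat g$. So $g_i\to g$ weak-$*$, and therefore $\hat g_i\to\hat g$ and $\nu_{g_i}\to\nu_g$ pointwise. By \eqref{gain 1}, letting first $i\to\infty$ and then $\Lambda\to\infty$,
\[
Q^+(g_i,g_i)-Q^+(g,g)=Q^+(g_i+g,g_i-g)\to0
\]
almost everywhere. By \eqref{crude} this convergence also holds in $L^1$. Together with \eqref{Q by D}, this shows that
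\[
\nu_gg_i=Q^+(g_i,g_i)-Q(g_i,g_i)+(\nu_g-\nu_{g_i})g_i
\]
converges in $L^1$. Hence $g_i\to g$ in $L^1$. Fatou's lemma gives $D(g)=0$, so $g=\mu$.

By dominated convergence, $F(s_i)\to\mu$ in $L^1_{x,v}$ and $H(F(s_i))\to H(\mu)$. Since $H(F(s))$ is nonincreasing, the Csisz\'ar--Kullback--Pinsker inequality
\[
\|F-\mu\|_{L^1_{x,v}}^2\leq2\big(H(F)-H(\mu)\big)
\]
shows that $F(s)\to\mu$ in $L^1_{x,v}$ as $s\to\infty$.\medskip

\noindent Step 3. (Uniform convergence.) The function $w=F-\mu$ satisfies
\[
\cT w+\nu_\mu w=S,\qquad S=Q^+(F+\mu,w)-F\nu_w,\qquad\nu_\mu\geq\nu_0.
\]
Let $d(s,x)=\int\jp v|w|\,dv$. This function is bounded, and $\|d(s)\|_{L^1}\to0$ by Step 2 and the weighted bound. By \eqref{crude} and \eqref{gain 2}, we have $|S|\leq C\jp v^{1-k}$ and $|S|\leq Cd^{1/3}$. We apply Duhamel's formula and Lemma \ref{Lem rays}, with $\beta=0$ and $\Phi=Cd^{1/3}$. Since $\|\Phi(\tau)\|_{L^1}\to0$, we obtain
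\[
\limsup_{s\to\infty}\|d(s)\|_{L^\infty}\leq C(\zeta+V^{-1})
\]
for all $\zeta\in(0,m]$ and $V\geq1$. Thus $\|d(s)\|_{L^\infty}\to0$, and so $\|S(s)\|_0\to0$. Duhamel's formula now gives $\|w(s)\|_0\to0$. Interpolation with the bound on $\|w(s)\|_k$ completes the proof.
\end{proof}

\subsection{Discussions}
Theorem \ref{Thm 1} can be read as a large data result. Let $F_0\geq0$ be any function with mass one and $\|F_0\|_k<\infty$. It may be discontinuous, may vanish on large sets, and may have arbitrarily large relative entropy. Then
\[
\partial_tF+v\cdot\nabla_xF=\frac1{\mathrm{Kn}}Q(F,F),\qquad F(0)=F_0,
\]
has a unique global bounded solution, converging uniformly to a Maxwellian, whenever
\[
\mathrm{Kn}\geq\varepsilon^{-1}(1+\|F_0\|_k)^N.
\]
To see this, apply the theorems to $f_0=F_0/\mathrm{Kn}$ with $R\equiv1$. By \eqref{local mass}, any regions of vacuum are filled within one unit of the collision time $s$. By uniqueness, the symmetries $(x_j,v_j)\mapsto(-x_j,-v_j)$ are preserved, so the same statement holds in a cube with specular reflection.

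For $R(t)=(1+t)^q$, the coefficient of the collision operator is integrable only when $q>1/4$. In that range the mechanism of \cite{L} applies directly, and the collisions die out. The range $0\leq q\leq1/4$, in which the gas thermalizes however small its mass, is the one for which the present argument is needed.

We close with what is not proved here. We have not optimized the exponent $N$, and the number of derivatives in Theorem \ref{Thm 2} is very large. We do not know whether smallness of $\|f_0\|_k$ alone suffices for rough data whose mass is too small for \eqref{smallness}. Theorem \ref{Thm 3} gives no rate, although in the static case it brings the solution into the regime where exponential relaxation is studied in \cite{GMM}. Finally, we have treated only the nonrelativistic equation. In the massless problem of \cite{STV} with $q\leq1/3$, the rays through a point form a two-dimensional family, so Lemma \ref{Lem rays} would have to be replaced.

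\begin{thebibliography}{99}

\bibitem{Ar} Arkeryd, L.: $L^\infty$ estimates for the space-homogeneous Boltzmann equation.
{\it J. Statist. Phys.} 31 (1983), 347--361.

\bibitem{AEP} Arkeryd, L., Esposito, R., Pulvirenti, M.: The Boltzmann equation for weakly inhomogeneous data.
{\it Comm. Math. Phys.} 111 (1987), 393--407.

\bibitem{As} Ars\'enio, D.: On the global existence of mild solutions to the Boltzmann equation for small data in $L^D$.
{\it Comm. Math. Phys.} 302 (2011), 453--476.

\bibitem{BD} Bardos, C., Degond, P.: Global existence for the Vlasov-Poisson equation in 3 space variables with small initial data.
{\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2 (1985), 101--118.

\bibitem{BGGL} Bardos, C., Gamba, I. M., Golse, F., Levermore, C. D.: Global solutions of the Boltzmann equation over $\bbr^D$ near global Maxwellians with small mass.
{\it Comm. Math. Phys.} 346 (2016), 435--467.

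\bibitem{BCD} Bedrossian, J., Coti Zelati, M., Dolce, M.: Taylor dispersion and phase mixing in the non-cutoff Boltzmann equation on the whole space.
arXiv:2211.05079.

\bibitem{BT} Bellomo, N., Toscani, G.: On the Cauchy problem for the nonlinear Boltzmann equation: global existence, uniqueness and asymptotic stability.
{\it J. Math. Phys.} 26 (1985), 334--338.

\bibitem{Ca} Carleman, T.: Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz.
{\it Almqvist \& Wiksell, Uppsala,} 1957.

\bibitem{CIP} Cercignani, C., Illner, R., Pulvirenti, M.: The mathematical theory of dilute gases.
{\it Springer-Verlag, New York,} 1994.

\bibitem{CLN} Chaturvedi, S., Luk, J., Nguyen, T. T.: The Vlasov-Poisson-Landau system in the weakly collisional regime.
{\it J. Amer. Math. Soc.} 36 (2023), 1103--1189.

\bibitem{CSZ} Chen, X., Shen, S., Zhang, Z.: Sharp global stability for the hard-sphere Boltzmann equation near equilibrium.
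arXiv:2610.38759.

\bibitem{DL} DiPerna, R. J., Lions, P.-L.: On the Cauchy problem for Boltzmann equations: global existence and weak stability.
{\it Ann. of Math.} 130 (1989), 321--366.

\bibitem{DHWY} Duan, R., Huang, F., Wang, Y., Yang, T.: Global well-posedness of the Boltzmann equation with large amplitude initial data.
{\it Arch. Ration. Mech. Anal.} 225 (2017), 375--424.

\bibitem{GLPS} Golse, F., Lions, P.-L., Perthame, B., Sentis, R.: Regularity of the moments of the solution of a transport equation.
{\it J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{GMM} Gualdani, M. P., Mischler, S., Mouhot, C.: Factorization of non-symmetric operators and exponential $H$-theorem.
{\it M\'em. Soc. Math. Fr.} 153 (2017).

\bibitem{Guo} Guo, Y.: Decay and continuity of the Boltzmann equation in bounded domains.
{\it Arch. Ration. Mech. Anal.} 197 (2010), 713--809.

\bibitem{HJKLP} He, L., Jiang, J.-C., Kim, J.-I., Lee, D., Park, S.: A kinetic concentration criterion for large-data Boltzmann dynamics.
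arXiv:2610.12093.

\bibitem{HLPZ} Hu, X., Liu, S., Peng, H., Zhou, Y.: Low-regularity global well-posedness for the Boltzmann equation near vacuum.
arXiv:2604.04526.

\bibitem{IS} Illner, R., Shinbrot, M.: The Boltzmann equation: global existence for a rare gas in an infinite vacuum.
{\it Comm. Math. Phys.} 95 (1984), 217--226.

\bibitem{KS} Kaniel, S., Shinbrot, M.: The Boltzmann equation I. Uniqueness and local existence.
{\it Comm. Math. Phys.} 58 (1978), 65--84.

\bibitem{L} Lee, H.: Asymptotic behaviour of the relativistic Boltzmann equation in the Robertson-Walker spacetime.
arXiv:1307.5688.

\bibitem{L2} Lee, H.: Global solutions of the Vlasov-Poisson-Boltzmann system in a cosmological setting.
{\it J. Math. Phys.} 54 (2013).

\bibitem{Li} Lions, P.-L.: Compactness in Boltzmann's equation via Fourier integral operators and applications I, II.
{\it J. Math. Kyoto Univ.} 34 (1994), 391--427, 429--461.

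\bibitem{STV} Strain, R. M., Taylor, M., Velozo Ruiz, R.: Future global stability of Maxwell-J\"uttner equilibria and vacuum for the massless Boltzmann equation on FLRW spacetimes.
arXiv:2606.00175.

\bibitem{U} Ukai, S.: On the existence of global solutions of mixed problem for non-linear Boltzmann equation.
{\it Proc. Japan Acad.} 50 (1974), 179--184.

\bibitem{V} Villani, C.: A review of mathematical topics in collisional kinetic theory.
{\it Handbook of mathematical fluid dynamics, Vol. I,} 71--305, {\it North-Holland, Amsterdam,} 2002.

\end{thebibliography}
\end{document}
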